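\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\pa{\partial}
\def\les{\lesssim}
\def\ep{\epsilon}
\def\la{\lambda}
\def\Om{\Omega}
\def\Ga{\Gamma}
\def\Si{\Sigma}
\def\cK{\mathcal{K}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\allowdisplaybreaks

\begin{document}

\title{Scattering for the defocusing energy critical wave equation\\ outside an arbitrary absorbing obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\pa_t^2u-\Delta u+u^5=0$ outside a smooth compact obstacle in $\R^3$, with the absorbing boundary condition $\pa_\nu u+\alpha\pa_tu=0$, $\alpha>0$. We prove that every finite energy solution exists for all positive times and converges in the energy norm to a free wave. Nothing is assumed about the shape of the obstacle, the size of the data or the size of $\alpha$. The proof combines Morawetz and Strichartz estimates with a rigidity theorem for solutions that lose no energy at the boundary.
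\end{abstract}

\section{Introduction}

We consider the long time behavior of large real solutions of the defocusing energy critical wave equation
\begin{equation}\label{maineq}
\Box u+u^5=0\ \text{ in }\Om,\qquad \pa_\nu u+\alpha\,\pa_tu=0\ \text{ on }\pa\Om,\qquad \Box=\pa_t^2-\Delta,
\end{equation}
where $\Om\subset\R^3$ is the exterior of an obstacle and $\alpha$ is a positive function on its surface.

Without an obstacle, global regularity is due to Struwe \cite{Struwe}, Grillakis \cite{Grillakis} and Shatah--Struwe \cite{ShSt}, and scattering to Bahouri--Shatah \cite{BS} and Bahouri--G\'erard \cite{BG}. For reflecting obstacles, global existence does not depend on the shape. It was proved by Smith--Sogge \cite{SS95} in the convex case, and in general by Burq--Lebeau--Planchon \cite{BLP} and Burq--Planchon \cite{BP} for the Dirichlet and Neumann conditions. Much less is known about scattering. With the Dirichlet condition it holds outside star-shaped obstacles, by Blair--Smith--Sogge \cite{BSS}, and outside certain illuminated ones \cite{AS}. With the Neumann condition it holds for radial solutions outside a ball \cite{DL}. Recently Lafontaine--Laurent \cite{LL} treated the Dirichlet problem outside two strictly convex bodies. For a class of weakly trapping obstacles they reduced scattering to the nonexistence of solutions with precompact trajectory.

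All these scattering results restrict the shape of the obstacle. The boundary condition in \eqref{maineq} is the basic example in the dissipative scattering theory of Lax--Phillips \cite{LP}. For linear waves, absorption removes the obstruction to uniform decay caused by trapped rays, see \cite{Ralston}, \cite{Aloui}. This raises the question whether large nonlinear waves scatter outside every absorbing obstacle. Nonlinear stabilization theory does not answer it. The boundary damping theorem of Lasiecka--Tataru \cite{LaTa} concerns bounded domains and at most cubic growth. The results of \cite{DLZ}, \cite{JL}, \cite{Laurent} for higher powers use interior damping, either on a compact domain or active near infinity. We show that the answer is yes.

\subsection{The exterior domain}
Let $\cK\subset\R^3$ be the closure of a bounded open set with smooth boundary $\Ga$, such that $\Om=\R^3\setminus\cK$ is connected. The unit normal $\nu$ points out of $\Om$, and $\alpha\in C^\infty(\Ga)$ is positive. After scaling we may assume that $\cK\subset B_1$, where $B_R=\{|x|<R\}$. We write
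\[
\Om_R=\Om\cap B_R,\qquad \Si_I=I\times\Ga,\qquad \pa u=(u_t,\nabla u),\qquad u_\nu=\pa_\nu u,
\]
and $\nabla_\Ga$ is the tangential gradient. We fix a cutoff $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$.

\subsection{Energy and boundary flux}
Let $\dot H^1(\Om)=\{f\in L^6:\nabla f\in L^2\}$, with norm $\|\nabla f\|_{L^2}$, and let $\cE=\dot H^1(\Om)\times L^2(\Om)$. Put $u[t]=(u(t),u_t(t))$. The linear problem
\begin{equation}\label{lineq}
\Box\psi=f\ \text{ in }\Om,\qquad \psi_\nu+\alpha\psi_t=0\ \text{ on }\Ga
\end{equation}
is solved by a contraction semigroup on $\cE$ and Duhamel's formula, see \cite{LP}. Mixed norms $L^pL^q$ are always $L^p_tL^q_x$. A \emph{solution} of \eqref{maineq} is a function $u\in L^5_{loc}L^{10}$ which solves \eqref{lineq} with $f=-u^5$. Its energy
\[
E(t)=\int_\Om e(t,x)\,dx,\qquad e=\frac12|\pa u|^2+\frac16u^6,
\]
satisfies
\begin{equation}\label{energy}
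E(t_2)+\int_{t_1}^{t_2}\!\!\int_\Ga\alpha u_t^2\,d\sigma dt=E(t_1).
\end{equation}
A \emph{free wave} is a finite energy solution of $\Box\psi=0$ on $\R^{1+3}$.

\subsection{Statement of the main theorem}

\begin{thm}\label{main}
Let $\cK$ and $\alpha$ be as above, and let $u[0]\in\cE$ have energy $E_0$.
\begin{itemize}
\item[(1)] Equation \eqref{maineq} has a unique solution on $[0,\infty)$ with these data, and
\[
\sup_{t\ge0}\|u\|_{L^5L^{10}([t,t+1]\times\Om)}\le\exp\big(C(1+E_0)^C\big),
\]
where $C$ depends only on $\cK$ and $\alpha$.
\item[(2)] The solution belongs to $L^4L^{12}\cap L^5L^{10}([0,\infty)\times\Om)$, and for every $R$
\[
\int_0^\infty\!\!\int_{\Om_R}(|\pa u|^2+u^2)\,dxdt+\int_0^\infty\!\!\int_\Ga(|\pa u|^2+u^2)\,d\sigma dt<\infty .
\]
\item[(3)] There is a free wave $u_+$ such that
\[
\lim_{t\to\infty}\|\pa(u-u_+)(t)\|_{L^2(\Om)}=0 .
\]
\end{itemize}
\end{thm}

\begin{Remark}
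The obstacle may have several components, deep cavities and stably trapped rays. The absorption may be arbitrarily weak, but it must be positive at every point of $\Ga$. The theorem says nothing about the Dirichlet or Neumann problem.
\end{Remark}

\begin{Remark}
Part (1) is a step toward parts (2) and (3), which are the main assertions. Their proof uses compactness. It gives neither a rate of convergence nor a bound for the global norms in terms of $E_0$.
\end{Remark}

\subsection{Comments on the proof}
The identity \eqref{energy} controls $u_t$ and $u_\nu$ on the boundary for all time. A Morawetz multiplier $X\cdot\nabla u$ also produces the boundary term
\[
(X\cdot\nu)\Big(\frac12|\nabla_\Ga u|^2+\frac16u^6\Big).
\]
This term has a useful sign only for special shapes, and the dissipation does not see it. We therefore have to exclude a wave which oscillates forever in a cavity while its boundary values stay at rest.

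In Section \ref{sec:lin} we prove global Strichartz estimates for \eqref{lineq}. Locally they follow from the Dirichlet estimates of \cite{BSS}, by the cosine formula and hidden regularity of Lasiecka--Lions--Triggiani \cite{LLT} and the Christ--Kiselev lemma \cite{CK}. We also prove a version of the tangential trace estimate of Lasiecka--Triggiani \cite{LT} with sources in $L^1L^2$. The passage to infinite time follows Smith--Sogge \cite{SS00}.

In Section \ref{sec:unit} we bound the Strichartz norm on unit intervals by the energy. As in the work of Bourgain \cite{Bourgain}, Nakanishi \cite{Nakanishi} and Tao \cite{Tao}, a large norm produces many bubbles of concentration. The conformal identity of Morawetz \cite{Morawetz} limits the number of scales at which bubbles can be seen from any one of them, and this limits their total number.

Section \ref{sec:rig} is the main step. As is usual in stabilization problems, a weak limit of time translates of $u$ satisfies $v_t=v_\nu=0$ on $\Ga$. We show that its trace $h$ vanishes. A solution of least energy with this trace has a precompact trajectory. This is in the spirit of Kenig--Merle \cite{KM}, but fixing $h$ makes a profile decomposition unnecessary. Duhamel's formula and the flux through light cones, used as in \cite{Tao} and \cite{KV}, give pointwise decay in space. An invariant measure then turns the equation into a family of Helmholtz equations. A Carleman estimate of the kind used to exclude embedded eigenvalues \cite[Section 14.7]{Hormander} shows that some minimal solution is static near infinity. For time periodic solutions of the Einstein equations, stationarity near infinity was obtained through unique continuation by Alexakis--Schlue \cite{AlSc}.

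The shape of $\cK$ drops out at the next step. The difference of two time translates of $v$ has zero Cauchy data on $\Ga$, so its extension by zero solves a wave equation on the whole space. We can therefore continue its vanishing inward through the obstacle, using the inequality of Kenig--Ruiz--Sogge \cite{KRS}.

In Section \ref{sec:scat} we deduce that the boundary term above tends to zero. This gives decay of the potential energy, and scattering follows as in \cite{BS}, \cite{BSS}.

Throughout, $A\les B$ means $A\le CB$ with $C$ depending only on $\cK$ and $\alpha$, unless other dependence is indicated.

\section{Multiplier identities and Strichartz estimates}\label{sec:lin}

Let $\theta\in\{0,1\}$, and set
\[
f=\Box\psi+\theta\psi^5,\qquad \cL=\frac12(\psi_t^2-|\nabla\psi|^2)-\frac\theta6\psi^6,\qquad e=\psi_t^2-\cL .
\]
For a vector field $X(x)$ and a function $q(x)$ put $M\psi=X\cdot\nabla\psi+q\psi$. Direct computation gives
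\begin{align}
\pa_te&=\dv(\psi_t\nabla\psi)+f\psi_t,\label{id1}\\
\pa_t(\psi_tM\psi)&=\dv\Big(M\psi\,\nabla\psi+\cL X-\frac12\psi^2\nabla q\Big)-B+fM\psi,\label{id2}
\end{align}
where
\[
B=\pa_iX_j\,\pa_i\psi\,\pa_j\psi+\cL\dv X-q(\psi_t^2-|\nabla\psi|^2-\theta\psi^6)-\frac12\psi^2\Delta q .
\]

We call $\psi$ \emph{admissible} on a compact interval $I$ if $\psi[\cdot]\in C(I;\cE)$, $\Box\psi\in L^1L^2$, the mollifications of $\psi$ in time take values in $H^2_{loc}(\overline\Om)$, and $\psi_t,\psi_\nu\in L^2(\Si_I)$. Here the boundary values are defined as distributions through the mollifications. We use the same term on $\Om_4$. Solutions of \eqref{lineq} with $f\in L^1L^2$ are admissible, by the energy identity and elliptic regularity. Integrated forms of \eqref{id1} and \eqref{id2} are always obtained for the mollifications first, and then by passing to the limit.

Take $\theta=q=0$ and $X\in C_c^\infty(B_2)$ with $X=\nu$ on $\Ga$. Polarizing \eqref{id2} gives, for $|I|\le1$,
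\begin{equation}\label{rellich}
\begin{split}
\Big|\int_{\Si_I}(\nabla_\Ga\psi\cdot\nabla_\Ga w-\psi_tw_t-\psi_\nu w_\nu)\Big|
&\les\big(\|\pa\psi\|_{L^\infty L^2}+\|\Box\psi\|_{L^1L^2}\big)\|\pa w\|_{L^\infty L^2}\\
&\quad+\|\Box w\|_{L^1L^2}\|\pa\psi\|_{L^\infty L^2}.
\end{split}
\end{equation}
The case $w=\psi$ shows that the trace of an admissible function lies in $H^1(\Si_I)\subset L^6(\Si_I)$. So mollification also justifies the identities with $\theta=1$, $f=0$ for solutions of \eqref{maineq}. It shows as well that solutions of the Dirichlet problem on $\Om_4$ are admissible and obey the first bound in
\begin{equation}\label{dir}
\|\psi_\nu\|_{L^2(\Si_I)}+\|\psi\|_{L^4L^{12}}\les\|\psi[t_0]\|_{H^1_0\times L^2}+\|\Box\psi\|_{L^1L^2},\qquad t_0\in I,\quad|I|\le1 .
\end{equation}
The second bound is Theorem 1.1 of \cite{BSS} with Duhamel's formula. On $\R^{1+3}$ the $L^4L^{12}$ estimate holds globally in time. We shall often use the interpolation inequality
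\begin{equation}\label{interp}
\|\psi\|_{L^5L^{10}}^5\le\|\psi\|_{L^\infty L^6}\|\psi\|_{L^4L^{12}}^4,
\end{equation}
and the inclusion $L^\infty L^6\cap L^4L^{12}\subset L^8L^8$.

For $h\in H^{1/2}(\Ga)$ let
\[
Wh(x)=\dv\int_\Ga\frac{h(y)\nu(y)}{4\pi|x-y|}\,d\sigma(y)
\]
be the double layer potential. It is harmonic with finite Dirichlet integral on each side of $\Ga$, and is $O(|x|^{-2})$ at infinity. Its trace from $\Om$ minus its trace from $\cK$ is $h$, and its normal derivative has no jump, see \cite{McLean}. If $\psi$ has trace $h$, then in $\R^{1+3}$
\begin{equation}\label{jump}
\Box(1_\Om\psi)=1_\Om\Box\psi+\psi_\nu\delta_\Ga+\dv(h\nu\delta_\Ga),\qquad -\Delta Wh=\dv(h\nu\delta_\Ga).
\end{equation}

\begin{Prop}\label{linear}
For every $R$, solutions of \eqref{lineq} on $I=[0,\infty)$ satisfy
\[
\|\pa\psi\|_{L^\infty L^2}+\|\psi\|_{L^4L^{12}}+\|\psi\|_{H^1(\Si_I)}+\|\psi\|_{H^1(I\times\Om_R)}\les_R\|\psi[0]\|_{\cE}+\|f\|_{L^1L^2}.
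\]
\end{Prop}

We need a local lemma, in which no boundary condition is imposed.

\begin{Lem}\label{local}
Let $|I|=1$, and let $\psi$ be admissible on $I$ and vanish for $|x|\ge3$. Put
\[
N=\|\pa\psi\|_{L^\infty L^2}+\|\Box\psi\|_{L^1L^2}+\|(\psi_t,\psi_\nu)\|_{L^2(\Si_I)},\qquad\beta=\|(\psi,\psi_t,\psi_\nu)\|_{L^2(\Si_I)}.
\]
Then $\|\psi\|_{L^4L^{12}}\les N$, and $\|\psi\|_{H^1(\Si_I)}\le\ep N+C_\ep\beta$ for every $\ep>0$.
\end{Lem}

\begin{proof}
Let $h$ be the trace of $\psi$. By \eqref{rellich}, $\|h\|_{H^1(\Si_I)}\les N$. Interpolating on $\Ga$ and averaging in time, we find $t_0\in I$ with $\|h(t_0)\|_{H^{1/2}}^2\les\beta N$.

Let $Pg$ be the harmonic function on $\Om_4$ equal to $g$ on $\Ga$ and to $0$ on $\pa B_4$. Let $\Lambda$ be the square root of the positive Dirichlet Laplacian on $\Om_4$. Write $\psi=\psi^D+w$, where $\psi^D$ solves the Dirichlet problem with source $\Box\psi$ and data $(\psi(t_0)-Ph(t_0),\psi_t(t_0))$. By \eqref{dir},
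\[
\|\psi^D\|_{L^4L^{12}}+\|w_\nu\|_{L^2(\Si_I)}\les N .
\]
The function $w$ solves $\Box w=0$, has trace $h$, and $w[t_0]=(Ph(t_0),0)$. Hence \eqref{id1} gives
\[
\|\pa w\|_{L^\infty L^2}^2\les\|h(t_0)\|_{H^{1/2}}^2+\|h_t\|_{L^2(\Si_I)}\|w_\nu\|_{L^2(\Si_I)}\les\beta N .
\]
Now apply \eqref{rellich} to the pair $\psi,w$. Their traces agree, so
\[
\|\nabla_\Ga h\|_{L^2(\Si_I)}^2\les\beta^2+\beta N+N(\beta N)^{1/2}.
\]
This proves the second assertion.

For the first, apply Duhamel's formula to the pair $(w-Ph,w_t)$, which vanishes at $t_0$:
\[
w(t)=Ph(t)-\int_{t_0}^t\cos((t-s)\Lambda)Ph_t(s)\,ds .
\]
The term $Ph$ has norm $O(N)$ in $L^\infty H^1\cap L^2H^{3/2}\subset L^4H^{5/4}\subset L^4L^{12}$. For the integral, let $\varphi$ be a finite sum of Dirichlet eigenfunctions and $y(s)=\Lambda^{-1}e^{\pm is\Lambda}\varphi$. Green's formula gives $\langle Pg,\Lambda^2y\rangle=-\int_\Ga g\,\overline{y_\nu}$, and $\|y_\nu\|_{L^2(\Si_I)}\les\|\varphi\|_{L^2}$ by \eqref{dir}. By duality,
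\[
\Big\|\int_Ie^{\mp is\Lambda}Pg(s)\,ds\Big\|_{H^1_0}\les\|g\|_{L^2(\Si_I)} .
\]
Together with \eqref{dir}, this shows that $g\mapsto\int_I\cos((t-s)\Lambda)Pg(s)ds$ is bounded from $L^2(\Si_I)$ to $L^4L^{12}$. The Christ--Kiselev lemma \cite{CK}, \cite{SS00} says that an integral operator bounded from $L^p_t$ to $L^q_t$ with $p<q$, between Banach valued functions, remains bounded when its kernel is restricted to $s<t$ or to $s>t$. Thus $\|w\|_{L^4L^{12}}\les N$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{linear}}]
By Duhamel's formula we may take $f=0$ and $\|\psi[0]\|_\cE=1$. We work on $I=[0,T]$ with $T\ge4$ an integer, where all norms are finite, and obtain bounds independent of $T$. Write $\Si=\Si_I$ and let $h$ be the trace of $\psi$. The energy identity gives
\[
\|\pa\psi\|_{L^\infty L^2}+\|(\psi_t,\psi_\nu)\|_{L^2(\Si)}\les1 .
\]
In \eqref{id2} choose $q=(1+|x|^2)^{-1/2}$ and $X=qx$. Then $B\ge\frac12q^3|\pa\psi|^2+\frac32q^5\psi^2$. With Hardy's inequality we get
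\begin{equation}\label{mor}
\|\psi\|_{H^1(I\times\Om_R)}\les_R1+\|h\|_{H^1(\Si)} .
\end{equation}
For free waves the same bound holds on $\R\times B_R$, without the boundary term.

Let $N_j$ be the quantity $N$ of Lemma \ref{local} for $\chi\psi$ on $[j,j+1]$. By \eqref{id1}, the energy of $\chi\psi$ differs from its average over this interval only by the source and boundary terms. Therefore
\begin{equation}\label{Nj}
\sum_jN_j^2\les1+\|\psi\|_{H^1(I\times\Om_3)}^2\les1+\|h\|_{H^1(\Si)}^2 .
\end{equation}
Summing the second estimate of Lemma \ref{local} with $\ep$ small, we obtain
\begin{equation}\label{toL2}
\|h\|_{H^1(\Si)}\les1+\|h\|_{L^2(\Si)} .
\end{equation}

To remove the last term we evaluate Kirchhoff's formula inside the obstacle. Let $\psi^F$ be the free wave with data $(1-\chi)\psi[0]$. By \eqref{jump} and Huygens' principle, for $t\ge4$ and $x$ in the interior of $\cK$,
\[
0=\psi^F(t,x)+\int_\Ga\frac{\psi_\nu(t-|x-y|,y)}{4\pi|x-y|}\,d\sigma+\dv\int_\Ga\frac{h(t-|x-y|,y)\nu(y)}{4\pi|x-y|}\,d\sigma .
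\]
A delay by $|x-y|$ changes $h(\cdot,y)$ by at most $|x-y|\,\|h_t(\cdot,y)\|_{L^2_t}$ in $L^2([4,T])$. Hence
\[
\|Wh(\cdot,x)\|_{L^2([4,T])}\les\|\psi^F(\cdot,x)\|_{L^2_t}+\int_\Ga\frac{\|(h_t,\psi_\nu)(\cdot,y)\|_{L^2_t}}{|x-y|}\,d\sigma,
\]
and so $\|Wh\|_{L^2([4,T]\times\cK)}\les1$.

The map $W:H^{1/2}(\Ga)\to L^2(\cK)$ is injective. Indeed, if $Wg=0$ in $\cK$, then in $\Om$ it is a decaying harmonic function with zero Neumann data. It vanishes there too, and so does its jump $g$. Since $H^1(\Ga)\subset H^{1/2}(\Ga)$ is compact, it follows that
\[
\|g\|_{H^{1/2}(\Ga)}\le\ep\|g\|_{H^1(\Ga)}+C_\ep\|Wg\|_{L^2(\cK)} .
\]
We use this for $t\ge4$ and the trace theorem for $t\le4$. Then \eqref{toL2} gives $\|h\|_{H^1(\Si)}\les1$, which bounds \eqref{mor} and \eqref{Nj}.

Lemma \ref{local} now gives $\|\chi\psi\|_{L^4L^{12}}^4\les\sum N_j^4\les1$. The function $(1-\chi)\psi$ solves the wave equation on $\R^3$ with a source $F$ which is supported in $B_3$ and has norm $O(1)$ in $L^2L^2$. The dual of the local energy estimate for free waves is
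\begin{equation}\label{dual}
\Big\|\int e^{\pm is|\nabla|}F(s)\,ds\Big\|_{L^2}\les\|F\|_{L^2L^2}.
\end{equation}
The free Strichartz estimate and the Christ--Kiselev lemma then give $\|(1-\chi)\psi\|_{L^4L^{12}}\les1$.
\end{proof}

By Proposition \ref{linear} and \eqref{interp}, the usual contraction argument in $L^5L^{10}$ applies to \eqref{maineq}. All data in $\cE$ have a unique maximal forward solution. If its lifespan is finite, then its $L^5L^{10}$ norm is infinite.

\section{A spacetime bound on unit intervals}\label{sec:unit}

Part (1) of Theorem \ref{main} follows from the continuation criterion just stated and the next proposition.

\begin{Prop}\label{unit}
Let $u$ be a solution on a compact interval $I$ with $|I|\le1$, and suppose that its energy is at most $E$, where $E\ge1$. Then $\|u\|_{L^5L^{10}(I\times\Om)}\le\exp(CE^C)$.
\end{Prop}

\subsection{The conformal energy estimate}
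In the next lemma the origin of coordinates is any point of $I\times\R^3$. We write $r=|x|$ and $\varrho=(t^2+r^2)^{1/2}$.

\begin{Lem}\label{conformal}
Let $u$ be a solution on an interval $I$ of any length. For $t\in I$ and $s\ge|t|$,
\[
\int_{\Om\cap\{r\le s\}}\varrho^2u^6(t)\,dx\les\int_{\Om\cap\{r\le5s\}}(r^2e+u^2)(0)\,dx+\Big|\int_0^t\!\!\int_{\Ga\cap\{r\le5s\}}b\,d\sigma dt'\Big|,
\]
where $b=\varrho^2|u_tu_\nu|+\varrho re+\varrho|u||\pa u|$.
\end{Lem}

\begin{proof}
For $X=x$ and $q=1$ we have $Mu=x\cdot\nabla u+u$ and $B=e+\frac13u^6$. Put
\begin{align*}
Q&=\varrho^2e+2tu_tMu+2uMu\\
&=\frac12(tu_t+x\cdot\nabla u+2u)^2+\frac12|t\nabla u+xu_t|^2+\frac12|x\times\nabla u|^2+\frac16\varrho^2u^6,\\
J&=\varrho^2u_t\nabla u+2t(Mu\,\nabla u+\cL x)+2uu_t\,x .
\end{align*}
By \eqref{id1} and \eqref{id2}, $\pa_tQ=\dv J-\frac23tu^6$. Integrate this from $0$ to $t$ against a cutoff equal to $1$ for $r\le3s$ and to $0$ for $r\ge4s$. The last term has a favorable sign for either sign of $t$. Moreover $Q(0)\les r^2e+u^2$, and $|J\cdot\nu|\les b$ on $\Ga$.

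Since $|J|\les\varrho^2e+u^2$, the derivative of the cutoff contributes at most
\[
C\sup_{t'}\int_A(s^2e+u^2)(t')\,dx,\qquad A=\Om\cap\{3s\le r\le4s\},
\]
with $t'$ between $0$ and $t$. Integrating \eqref{id1} over the domain of dependence of $A$ gives
\[
\int_Ae(t')\le\int_{\Om\cap\{2s\le r\le5s\}}e(0)+\Big|\int_0^t\!\!\int_{\Ga\cap\{2s\le r\le5s\}}|u_tu_\nu|\Big| .
\]
Finally $\|u(t')\|_{L^2(A)}\le\|u(0)\|_{L^2(A)}+s\sup\|u_t\|_{L^2(A)}$. So this contribution is also bounded by the right side of the lemma.
\end{proof}

\subsection{Counting the concentration bubbles}

\begin{proof}[\textbf{Proof of Proposition \ref{unit}}]
Use \eqref{id2} with $\theta=1$, $q=0$ and the vector field of \eqref{rellich}. The boundary term is $u_\nu^2+\cL=u_\nu^2+u_t^2-e$. By \eqref{energy} and the boundary condition,
\begin{equation}\label{trace}
\int_{\Si_I}e\les E .
\end{equation}

The domain satisfies an interior cone condition, with cones of some height $\ell_0>0$. For $\la\le\ell_0$, Sobolev's integral formula on a cone \cite[Lemma 4.15]{AF} and Hedberg's estimate \cite{Hedberg} give
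\begin{equation}\label{hedberg}
|u(t,x)|\les\la^{-3}\int_{\Om\cap B(x,\la)}|u(t)|+\la\,G(t,x),
\end{equation}
where $G(t)$ is the Hardy--Littlewood maximal function of $1_\Om|\nabla u(t)|$. After subdividing, we may assume $|I|\le\ell_0$. Split $I$ into consecutive intervals $I_1,\dots,I_n$ on which the $L^5L^{10}$ norm equals $1$, and a remainder on which it is smaller. We must bound $n$. By Proposition \ref{linear}, $\|u\|_{L^4L^{12}(I_j\times\Om)}\les E^{1/2}$.

\smallskip
\emph{Step 1: each interval contains a bubble.} Let $\eta=cE^{-4}$ with $c$ small. We claim that there are $z_j=(t_j,x_j)\in I_j\times\Om$ and $0<\la_j\le|I_j|$ with
\begin{equation}\label{bubble}
\int_{\Om\cap B(x_j,\la_j)}|u(t_j)|\ge\eta\la_j^{5/2}.
\end{equation}
If not, optimizing \eqref{hedberg} over $\la\le|I_j|$ gives $|u|\le C\eta|I_j|^{-1/2}+C\eta^{2/3}G^{1/3}$ on $I_j$. Write $|u|=u_1+u_2$ with $u_1=\min(|u|,C\eta|I_j|^{-1/2})$. Then
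\[
\|u_1(t)\|_{L^{10}}^5\les\eta^2|I_j|^{-1}E^{1/2},\qquad\|u_2(t)\|_{L^6}\les\eta^{2/3}E^{1/6}.
\]
Applying \eqref{interp} to $u_2$, we get $1\les\eta^2E^{1/2}+\eta^{2/3}E^{13/6}$. This is false for small $c$.

\smallskip
\emph{Step 2: few scales are seen from one bubble.} Fix $i$, move the origin to $z_i$, and put $D_j=|z_j-z_i|+\la_j$. Let $\mu$ be the measure with density $e+u^2/\varrho^2$ on the union of $\{0\}\times\Om$ and $\Si_I$. Its mass is $O(E)$. On the time slice this is Hardy's inequality. On $\Si_I$ we use \eqref{trace} and Hardy's inequality in $t$:
\[
\int_{\Si_I}\frac{u^2}{\varrho^2}\le2\int_{\Si_I}\frac{(u-u(0))^2}{t^2}+2\pi\int_\Ga\frac{u(0)^2}{r}\les\int_{\Si_I}u_t^2+\|\nabla u(0)\|_{L^2}^2 .
\]
The integral over $\Ga$ was estimated by applying the divergence theorem to $u^2X/r$, with $X$ as in \eqref{rellich}.

By H\"older's inequality, the ball $\{r\le\delta\la_j\}$ contributes at most $C(\delta\la_j)^{5/2}E^{1/6}$ to \eqref{bubble}. This is less than half of the right side for $\delta=c'E^{-2}$ with $c'$ small. On the rest of the bubble, the integral of $u^6(t_j)$ is therefore $\gtrsim\eta^6$. There we also have $\varrho\ge\delta D_j/3$, as one sees by separating the cases $|z_j-z_i|\ge2\la_j$ and $|z_j-z_i|<2\la_j$. Since $b\les\varrho^2e+u^2$, Lemma \ref{conformal} with $s=D_j$ yields
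\[
\delta^2\eta^6\les\int_{\{\varrho\le6D_j\}}\frac{\varrho^2}{D_j^2}\,d\mu .
\]
Suppose that $m$ of the numbers $D_j$ differ pairwise by factors of at least $2$. The sum of the corresponding weights is bounded pointwise. Hence
\begin{equation}\label{scales}
m\les\delta^{-2}\eta^{-6}E\les E^{29}.
\end{equation}

\smallskip
\emph{Step 3: the total number.} Let $S_0=\{1,\dots,n\}$. Given a nonempty set $S_k$, put
\[
d_k=\operatorname{diam}\{z_j:j\in S_k\}+\max_{j\in S_k}\la_j .
\]
At most $18$ indices in $S_k$ have $\la_j>d_k/16$. Indeed their intervals $I_j$ do not overlap, are longer than $d_k/16$, and meet a common interval of length $d_k$. Divide the other indices into a bounded number of classes whose points $z_j$ have diameter at most $d_k/16$, and let $S_{k+1}$ be a largest class. Then $|S_k|\le18+C|S_{k+1}|$, and $d_{k+1}\le d_k/8$ if $S_{k+1}$ is nonempty.

Let $S_m$ be the first empty set, so that $n\le C^m$. Choose $i\in S_{m-1}$. For $k<m$ the number $\max_{j\in S_k}D_j$ lies in $[d_k/3,d_k]$. These $m$ numbers differ pairwise by factors of at least $8/3$. So \eqref{scales} applies, and $n\le\exp(CE^{29})$.
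\end{proof}

\section{Solutions with no boundary flux}\label{sec:rig}

We call a solution $v$ on $\R\times\Om$ \emph{lossless} if $v_t=0$ on $\R\times\Ga$. Then $v_\nu=0$ there, the energy is constant, and the trace of $v$ is a function $h\in H^{1/2}(\Ga)$ independent of $t$.

\begin{Prop}\label{rigid}
The trace of every lossless solution is zero.
\end{Prop}

The proof occupies this section. Constants in it may depend on the given solution.

\subsection{Solutions of least energy}
Let $\mathcal X$ be the space $C(\R;L^2_{loc}(\overline\Om))$, with the metrizable topology of locally uniform convergence.

\begin{Lem}\label{compact}
Let $u_n$ be solutions with uniformly bounded energy, on intervals which exhaust $\R$. Suppose that $\pa_tu_n\to0$ in $L^2(\Si_I)$ for each bounded $I$. Then a subsequence converges in $\mathcal X$ to a lossless solution $v$. For every $t$ we have $u_n[t]\rightharpoonup v[t]$ in $\cE$ and $u_n(t)\to v(t)$ in $L^2(\Ga)$.
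\end{Lem}

\begin{proof}
By the energy bound and the equation, $u_n$ is equicontinuous in $L^2_{loc}(\overline\Om)$ and $\pa_tu_n$ is equicontinuous in $H^{-1}_{loc}(\Om)$. The Arzel\`a--Ascoli theorem and the compactness of the trace map give the stated convergence. The trace of $v$ is independent of $t$. By Proposition \ref{unit}, $v\in L^5_{loc}L^{10}$. Also $u_n^5\to v^5$ in $L^1_{loc}(\R\times\overline\Om)$, so
\[
\iint(-v_t\varphi_t+\nabla v\cdot\nabla\varphi+v^5\varphi)\,dxdt=0,\qquad\varphi\in C_c^\infty(\R\times\overline\Om).
\]
The time mollifications of $v$ are thus strong solutions of \eqref{lineq}, with the mollifications of $-v^5$ as sources. Passing to the limit in Duhamel's formula shows that $v$ is a solution.
\end{proof}

Fix the trace $h$ of some lossless solution. Let $E_*$ be the infimum of the energies of all lossless solutions with trace $h$, and let $\cM$ be the set of those with energy $E_*$. By Lemma \ref{compact} and weak lower semicontinuity, $\cM$ is a nonempty compact subset of $\mathcal X$. It is invariant under time translations.

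If $v_n\to v$ in $\cM$, then $v_n[0]\rightharpoonup v[0]$ and the energies are equal. Each term of the energy is weakly lower semicontinuous, so the convergence is strong. Hence $\{v[t]:v\in\cM,\ t\in\R\}$ is compact in $\cE$. In particular
\begin{equation}\label{tail}
\omega(R):=\sup_{v\in\cM}\sup_t\int_{|x|>R}e(t,x)\,dx\to0\qquad(R\to\infty).
\end{equation}

\subsection{Pointwise decay in space}

\begin{Lem}\label{pointwise}
There are $R_0\ge2$ and $C$ such that $|v(t,x)|\le C|x|^{-3/4}$ for all $v\in\cM$, all $t$ and almost all $|x|\ge R_0$.
\end{Lem}

\begin{proof}
No energy crosses $\Ga$. Integrating \eqref{id1} over a backward light cone, with a smooth weight $\zeta(y)\ge0$, we get for almost every vertex $(t,x)$
\begin{equation}\label{flux}
\frac16\int_{\Om\cap\{|x-y|\le T\}}\zeta(y)v^6(t-|x-y|,y)\,dy\le\int_\Om\zeta e(t-T)+\int_{t-T}^t\int_\Om|\nabla\zeta|e .
\end{equation}
In particular, the integral of $v^6$ over the whole cone is at most $6E_*$.

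The function $\tilde v=1_\Om v-Wh$ has no jump on $\Ga$. By \eqref{jump} it solves
\begin{equation}\label{ext}
\Box\tilde v=-1_\Om v^5\quad\text{in }\R^{1+3},
\end{equation}
and its trajectory is precompact in $\dot H^1\times L^2(\R^3)$. The free wave group tends weakly to zero. So in Duhamel's formula from time $t-T$, the free term tends weakly to zero as $T\to\infty$. Therefore
\begin{equation}\label{duh}
v(t,x)=Wh(x)-\int_\Om\frac{v^5(t-|x-y|,y)}{4\pi|x-y|}\,dy
\end{equation}
almost everywhere in $\R\times\Om$. The part of the integral with $|x-y|>T$ is $O(T^{-1/2})$, by \eqref{flux} and H\"older's inequality.

We first show that
\begin{equation}\label{little}
m(\rho):=\sup_{v\in\cM}\|v\|_{L^\infty(\R\times\{|x|\ge\rho\})}=o(\rho^{-1/2}).
\end{equation}
Let $\rho=|x_0|$ be large, and let $(t,x)$ lie in the cone $\mathcal C=\{t>0,\ |x-x_0|<\rho/2-t\}$. Fix a small $\delta>0$. By H\"older's inequality, the regions $|y|\le\delta\rho$ and $|y|\ge\rho/\delta$ contribute $O(\delta^{1/2}\rho^{-1/2})$ to the integral in \eqref{duh}. For the region between them, take $\zeta$ in \eqref{flux} to be a cutoff to that region and $T=2\rho/\delta$. The cone integral of $v^6$ over it is then $O(\delta^{-2}\omega(\delta\rho/2))$. So its part with $|x-y|\ge t/2$ contributes
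\[
O\big((\delta^{-2}\omega(\delta\rho/2))^{5/6}\,t^{-1/2}\big).
\]
Let $a>0$ be small. Recall that $t<\rho$ and $Wh=O(\rho^{-2})$ in $\mathcal C$. Choosing first $\delta$ small and then $\rho$ large, we obtain from \eqref{tail}
\[
|v(t,x)|\le at^{-1/2}+\int_{|x-y|<t/2}\frac{|v|^5(t-|x-y|,y)}{4\pi|x-y|}\,dy\quad\text{in }\mathcal C .
\]

Put $g=1_{\mathcal C}(|v|-2at^{-1/2})_+$. In the last integral $|v|^5\le16g^5+Ca^5t^{-5/2}$. The second term contributes at most $Ca^5t^{-1/2}\le at^{-1/2}$. Thus $0\le g\le16\,\Box^{-1}(g^5)$, where $\Box^{-1}$ is the forward solution operator, whose kernel is positive. The free Strichartz estimate gives
\[
\|g\|_{L^5L^{10}([0,t]\times\R^3)}\le C\|g\|_{L^5L^{10}([0,t]\times\R^3)}^5\quad\text{for all }t .
\]
The norm is finite, continuous in $t$ and zero at $t=0$. Hence $g=0$. It follows that $|v|\le5a\rho^{-1/2}$ near $(\rho/4,x_0)$. Since $\cM$ is invariant under time translations, \eqref{little} follows.

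Now choose $R$ so that $s^2m(s)^4\le\frac1{12}$ for $s\ge R$. In \eqref{duh} use \eqref{flux} for $|y|\le R$, and Newton's formula for radial densities for $|y|>R$. This gives
\[
m(\rho)\le\frac{C_R}{\rho}+\frac1{12}\int_R^\infty\frac{m(s)}{\max(s,\rho)}\,ds
\]
for $\rho\ge2R$, and for all $\rho\ge R$ after increasing $C_R$. For $\gamma=\frac12$ and $\gamma=\frac34$, the integral operator on the right maps $\rho^{-\gamma}$ to a function at most $\frac12\rho^{-\gamma}$. Iterating the inequality, starting from \eqref{little}, we obtain $m(\rho)\les\rho^{-3/4}$. The bound holds at every time by continuity.
\end{proof}

\subsection{Unique continuation from infinity}
We need a Carleman estimate which is uniform as the frequency tends to zero.

\begin{Lem}\label{carleman}
Let $\tau\in\R\setminus\{0\}$ and let $k\ge2$ be an integer. Suppose that $w\in L^2(\R^3)$ vanishes near the origin, and that $f=(\Delta+\tau^2)w$ satisfies $|x|^kf\in L^2$. Then
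\[
k\,\||x|^{k-2}w\|_{L^2}\le C\||x|^kf\|_{L^2},
\]
with an absolute constant $C$.
\end{Lem}

\begin{proof}
The function $\hat f=(\tau^2-|\xi|^2)\hat w$ lies in $H^k$ and is continuous. It vanishes on the sphere $|\xi|=|\tau|$, because $\hat w\in L^2$. For an $H^k$ function with this vanishing, Agmon's division theorem \cite[Theorem 3.2]{Agmon} says that $\xi^\beta\hat f/(\tau^2-|\xi|^2)\in H^{k-1}$ for $|\beta|\le2$. Thus $|x|^{k-1}\nabla^jw\in L^2$ for $j\le2$. By cutting off and mollifying we may assume $w\in C_c^\infty(\R^3\setminus\{0\})$.

Put $|x|=e^s$, $n=k-1$ and $\varphi=|x|^{n+1/2}w$. With norms on $\R\times S^2$ on the right sides,
\[
\||x|^{k-2}w\|_{L^2}=\|\varphi\|,\qquad F:=\||x|^kf\|_{L^2}=\|S\varphi-2n\varphi_s\|,
\]
where $S=\pa_s^2+A+\tau^2e^{2s}$ and $A=n^2-\frac14+\Delta_{S^2}$. Integration by parts gives
\[
F^2=\|S\varphi\|^2+4n^2\|\varphi_s\|^2+4n\|\tau e^s\varphi\|^2 .
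\]
The eigenvalues $n^2-(l+\frac12)^2$ of $A$ have modulus at least $n/2$. Pairing $S\varphi$ with $\operatorname{sgn}(A)\varphi$, we get
\[
\frac n2\|\varphi\|^2\le\|S\varphi\|\|\varphi\|+\|\varphi_s\|^2+\|\tau e^s\varphi\|^2\le F\|\varphi\|+\frac{F^2}{4n}.
\]
Hence $n\|\varphi\|\le3F$.
\end{proof}

\begin{Lem}\label{static}
Some $v\in\cM$ is independent of $t$ in $\{|x|>2R_0\}$.
\end{Lem}

\begin{proof}
Time translation is a continuous flow on the compact metric space $\cM$, so it has an ergodic invariant probability measure. Denote the expectation by $\mathbb E$. The flow induces a strongly continuous unitary group $e^{itD}$ on $L^2(\cM)$, and the kernel of $D$ consists of the constants. Let $\cH$ be their orthogonal complement.

Let $\zeta$ be a smooth cutoff, equal to $0$ for $|x|\le R_0$ and to $1$ for $|x|\ge2R_0$. Regard $v_0=v(0,\cdot)$ as a random function, and define functions of $x$ with values in $\cH$ by
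\[
w=\zeta(v_0-\mathbb Ev_0),\qquad f=\zeta(v_0^5-\mathbb Ev_0^5)+[\Delta,\zeta](v_0-\mathbb Ev_0).
\]
Testing \eqref{maineq} against functions of $x$ gives $-D^2v_0=\Delta v_0-v_0^5$ in distributions on $\Om$. The left side has mean zero. Therefore
\[
(\Delta+D^2)w=f,\qquad iDw=\zeta v_t(0)\in L^2(\R^3;\cH).
\]
The mean is the best constant approximation in $L^2(\cM)$, so Lemma \ref{pointwise} gives
\begin{equation}\label{fbound}
\|f(x)\|_\cH\le C|x|^{-3}\|w(x)\|_\cH+g(x),
\end{equation}
where $g\in L^2(\R^3)$ is supported in $\{|x|\le2R_0\}$.

By the spectral theorem we may identify $\cH$ with a space $L^2(Y)$ on which $D$ is multiplication by a real function $\tau(y)$, nonzero almost everywhere. For almost every $y$ we then have $(\Delta+\tau(y)^2)w_y=f_y$ and $\tau(y)w_y\in L^2(\R^3)$. Apply Lemma \ref{carleman} and integrate over $Y$. In the norm of $L^2(\R^3;\cH)$,
\begin{equation}\label{carl2}
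k\,\||x|^{k-2}w\|\le C\||x|^kf\|,\qquad k=2,3,\dots,
\end{equation}
whenever the right side is finite.

By Hardy's inequality $\||x|^{-1}w\|<\infty$. Induction with \eqref{fbound} and \eqref{carl2} shows that $\||x|^{k-2}w\|<\infty$ for every $k$. For large $k$ the first term of \eqref{fbound} can be absorbed in the left side of \eqref{carl2}, which leaves $\||x|^{k-2}w\|\le C(2R_0)^k$. Letting $k\to\infty$, we find that $w=0$ for $|x|>2R_0$.

Thus $v(0)=\mathbb Ev_0$ in that region for almost every $v$. By invariance, almost every $v$ has this value at all rational times, and hence at all times.
\end{proof}

\subsection{Unique continuation through the obstacle}
Theorem 2.1 of Kenig--Ruiz--Sogge \cite{KRS} implies that
\begin{equation}\label{krs}
\|e^{\ell}\psi\|_{L^4(\R^{1+3})}\le C\|e^{\ell}\Box\psi\|_{L^{4/3}(\R^{1+3})},\qquad\psi\in C_c^\infty,
\end{equation}
uniformly over real linear functions $\ell$. By mollification it holds for compactly supported $\psi\in L^4$ with $\Box\psi\in L^{4/3}$.

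\begin{Lem}\label{uc}
Let $w\in H^1_{loc}(\R^{1+3})$ vanish outside $\R\times B_R$ and solve $\Box w=Vw$, with $V\in L^2_{loc}(\R^{1+3})$. Then $w=0$.
\end{Lem}

\begin{proof}
Suppose not. After a time translation, $\Phi=|x|^2-\frac12t^2$ has a positive maximum on the support of $w$, attained at some point $z_0$. Then $\ell=d\Phi(z_0)\ne0$. Let $\langle\cdot,\cdot\rangle$ be the Minkowski product with quadratic form $|x|^2-t^2$, and put $y=z-z_0\in\R^{1+3}$. On the support of $w$,
\[
0\ge\Phi(z)-\Phi(z_0)=\ell(y)+\frac34\langle y,y\rangle+\frac14|y|^2 .
\]
Choose a vector $p$ with $\ell(p)=\frac34$. Near $y=0$ make the special conformal transformation
\[
Y=\frac{y+\langle y,y\rangle p}{\kappa},\qquad\kappa=1+2\langle p,y\rangle+\langle p,p\rangle\langle y,y\rangle .
\]
By conformal covariance, $\tilde w(Y)=\kappa w$ solves $\Box\tilde w=\kappa^2V\tilde w$. Near the origin its support lies in $\{\ell(Y)\le-c|Y|^2\}$.

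Let $\zeta$ be a cutoff equal to $1$ near the origin, supported in a ball on which $\|\kappa^2V\|_{L^2}$ is small. Apply \eqref{krs} to $\zeta\tilde w\in H^1\subset L^4$ with weight $e^{\la\ell}$, $\la>0$, and absorb the potential term by H\"older's inequality. We get
\[
\|e^{\la\ell}\zeta\tilde w\|_{L^4}\le C\|e^{\la\ell}[\Box,\zeta]\tilde w\|_{L^{4/3}}\le C'e^{-c'\la},
\]
because $\ell\le-c'<0$ on the support of the commutator term. Letting $\la\to\infty$ shows that $\tilde w$ vanishes near the origin. This contradicts the choice of $z_0$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{rigid}}]
Let $v\in\cM$ be given by Lemma \ref{static}, and fix $t_1\in\R$. The function
\[
w(t)=1_\Om\big(v(t+t_1)-v(t)\big)=\tilde v(t+t_1)-\tilde v(t)
\]
belongs to $H^1_{loc}(\R^{1+3})$ and vanishes for $|x|>2R_0$. By \eqref{ext} it solves $\Box w=Vw$ on $\R^{1+3}$, with $|V|\les1_\Om(v(t+t_1)^4+v(t)^4)$. Since $v\in L^8_{loc}L^8$, we have $V\in L^2_{loc}$. Lemma \ref{uc} gives $w=0$.

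So $v$ is a static solution of $-\Delta v+v^5=0$ with $v_\nu=0$. Testing with $v$ gives $\int_\Om(|\nabla v|^2+v^6)=0$. Hence $v=0$ and $h=0$.
\end{proof}

\section{Decay and scattering for the solution}\label{sec:scat}

Let $u$ be the global solution from part (1) of Theorem \ref{main}. By \eqref{energy}, $u_t$ and $u_\nu$ belong to $L^2([0,\infty)\times\Ga)$.

\begin{Prop}\label{decay}
As $t\to\infty$,
\[
\int_t^{t+1}\!\!\int_\Ga(e+u^2)\,d\sigma dt'\to0\qquad\text{and}\qquad\|u(t)\|_{L^6(\Om)}\to0 .
\]
\end{Prop}

\begin{proof}
Let $t_n\to\infty$, $u_n=u(t_n+\cdot)$ and $I=[0,1]$. By Lemma \ref{compact}, a subsequence converges to a lossless solution. Its trace is zero by Proposition \ref{rigid}. So the quantity $\beta$ of Lemma \ref{local}, for $\chi u_n$, tends to zero. The quantity $N$ stays bounded by Proposition \ref{unit}. Lemma \ref{local} gives $u_n\to0$ in $H^1(\Si_I)$, and hence in $L^6(\Si_I)$. The sequence $t_n$ was arbitrary, so the first limit follows.

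Next apply Lemma \ref{conformal} in the original coordinates, with $s=2t$ and $t\ge1$. Since $r\le1$ on $\Ga$,
\[
\int_{\Om_{2t}}u^6(t)\les\int_{\Om_{10t}}\frac{r^2}{t^2}\Big(e+\frac{u^2}{r^2}\Big)(0)+\int_0^t\!\!\int_\Ga\frac{(1+t')^2}{t^2}u_t^2+\frac1t\int_0^t\!\!\int_\Ga(e+u^2).
\]
The first two terms tend to zero by dominated convergence, using Hardy's inequality and \eqref{energy}. The third tends to zero by the first limit. Finally, by finite speed of propagation,
\[
\int_{|x|>2t}e(t)\le\int_{|x|>t}e(0)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of parts (2) and (3) of Theorem \ref{main}}]
For $T<T'$, Proposition \ref{linear} and \eqref{interp} give
\[
\|u\|_{L^4L^{12}([T,T']\times\Om)}\le CE_0^{1/2}+C\sup_{t\ge T}\|u(t)\|_{L^6}\,\|u\|_{L^4L^{12}([T,T']\times\Om)}^4 .
\]
By Proposition \ref{decay} the supremum is as small as we wish for large $T$. A continuity argument in $T'$ shows that $u\in L^4L^{12}([0,\infty)\times\Om)$. Then $u^5\in L^1L^2$ by \eqref{interp}, and Proposition \ref{linear} gives the rest of part (2).

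The function $\psi=(1-\chi)u$ satisfies
\[
\Box\psi=-(1-\chi)u^5+[\Delta,\chi]u\quad\text{on }[0,\infty)\times\R^3 .
\]
The first term is in $L^1L^2$. The second is in $L^2L^2$ and is supported in $B_3$. Let $U(t)$ be the free wave group. By Duhamel's formula and \eqref{dual}, $U(-t)\psi[t]$ converges in $\dot H^1\times L^2(\R^3)$ as $t\to\infty$. Let $u_+$ be the free wave whose data are the limit.

It remains to show that the energy of $\chi u$ tends to zero. Comparing this energy with its average over $I=[t,t+1]$, as in \eqref{Nj}, we get
\[
\|\pa(\chi u)(t)\|_{L^2}\les\|u\|_{H^1(I\times\Om_3)}+\|u_t\|_{L^2(\Si_I)}+\|u^5\|_{L^1L^2(I\times\Om)} .
\]
The right side tends to zero by part (2). This proves part (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} F.~Abou Shakra. Asymptotics of the critical nonlinear wave equation for a class of non-star-shaped obstacles. {\em J. Hyperbolic Differ. Equ.}, 10:495--522, 2013.

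\bibitem{AF} R.~Adams and J.~Fournier. {\em Sobolev spaces}. Second edition, Academic Press, 2003.

\bibitem{Agmon} S.~Agmon. Spectral properties of Schr\"odinger operators and scattering theory. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 2:151--218, 1975.

\bibitem{AlSc} S.~Alexakis and V.~Schlue. Non-existence of time-periodic vacuum space-times. {\em J. Differential Geom.}, 108:1--62, 2018.

\bibitem{Aloui} L.~Aloui. Stabilisation Neumann pour l'\'equation des ondes dans un domaine ext\'erieur. {\em J. Math. Pures Appl.}, 81:1113--1134, 2002.

\bibitem{BG} H.~Bahouri and P.~G\'erard. High frequency approximation of solutions to critical nonlinear wave equations. {\em Amer. J. Math.}, 121:131--175, 1999.

\bibitem{BS} H.~Bahouri and J.~Shatah. Decay estimates for the critical semilinear wave equation. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 15:783--789, 1998.

\bibitem{BSS} M.~Blair, H.~Smith, and C.~Sogge. Strichartz estimates for the wave equation on manifolds with boundary. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1817--1829, 2009.

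\bibitem{Bourgain} J.~Bourgain. Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case. {\em J. Amer. Math. Soc.}, 12:145--171, 1999.

\bibitem{BLP} N.~Burq, G.~Lebeau, and F.~Planchon. Global existence for energy critical waves in 3-D domains. {\em J. Amer. Math. Soc.}, 21:831--845, 2008.

\bibitem{BP} N.~Burq and F.~Planchon. Global existence for energy critical waves in 3-D domains: Neumann boundary conditions. {\em Amer. J. Math.}, 131:1715--1742, 2009.

\bibitem{CK} M.~Christ and A.~Kiselev. Maximal functions associated to filtrations. {\em J. Funct. Anal.}, 179:409--425, 2001.

\bibitem{DLZ} B.~Dehman, G.~Lebeau, and E.~Zuazua. Stabilization and control for the subcritical semilinear wave equation. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 36:525--551, 2003.

\bibitem{DL} T.~Duyckaerts and D.~Lafontaine. Scattering for critical radial Neumann waves outside a ball. {\em Rev. Mat. Iberoam.}, 38:659--703, 2022.

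\bibitem{Grillakis} M.~Grillakis. Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity. {\em Ann. of Math. (2)}, 132:485--509, 1990.

\bibitem{Hedberg} L.~Hedberg. On certain convolution inequalities. {\em Proc. Amer. Math. Soc.}, 36:505--510, 1972.

\bibitem{Hormander} L.~H\"ormander. {\em The analysis of linear partial differential operators II}. Springer, 1983.

\bibitem{JL} R.~Joly and C.~Laurent. Stabilization for the semilinear wave equation with geometric control condition. {\em Anal. PDE}, 6:1089--1119, 2013.

\bibitem{KM} C.~Kenig and F.~Merle. Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation. {\em Acta Math.}, 201:147--212, 2008.

\bibitem{KRS} C.~Kenig, A.~Ruiz, and C.~Sogge. Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators. {\em Duke Math. J.}, 55:329--347, 1987.

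\bibitem{KV} R.~Killip and M.~Visan. The defocusing energy-supercritical nonlinear wave equation in three space dimensions. {\em Trans. Amer. Math. Soc.}, 363:3893--3934, 2011.

\bibitem{LL} D.~Lafontaine and C.~Laurent. On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles. 2026. arXiv:2604.15947.

\bibitem{LLT} I.~Lasiecka, J.-L. Lions, and R.~Triggiani. Nonhomogeneous boundary value problems for second order hyperbolic operators. {\em J. Math. Pures Appl.}, 65:149--192, 1986.

\bibitem{LaTa} I.~Lasiecka and D.~Tataru. Uniform boundary stabilization of semilinear wave equations with nonlinear boundary damping. {\em Differential Integral Equations}, 6:507--533, 1993.

\bibitem{LT} I.~Lasiecka and R.~Triggiani. Uniform stabilization of the wave equation with Dirichlet or Neumann feedback control without geometrical conditions. {\em Appl. Math. Optim.}, 25:189--224, 1992.

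\bibitem{Laurent} C.~Laurent. On stabilization and control for the critical Klein--Gordon equation on a 3-D compact manifold. {\em J. Funct. Anal.}, 260:1304--1368, 2011.

\bibitem{LP} P.~Lax and R.~Phillips. Scattering theory for dissipative hyperbolic systems. {\em J. Funct. Anal.}, 14:172--235, 1973.

\bibitem{McLean} W.~McLean. {\em Strongly elliptic systems and boundary integral equations}. Cambridge University Press, 2000.

\bibitem{Morawetz} C.~Morawetz. The limiting amplitude principle. {\em Comm. Pure Appl. Math.}, 15:349--361, 1962.

\bibitem{Nakanishi} K.~Nakanishi. Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power. {\em Internat. Math. Res. Notices}, (1):31--60, 1999.

\bibitem{Ralston} J.~Ralston. Solutions of the wave equation with localized energy. {\em Comm. Pure Appl. Math.}, 22:807--823, 1969.

\bibitem{ShSt} J.~Shatah and M.~Struwe. Well-posedness in the energy space for semilinear wave equations with critical growth. {\em Internat. Math. Res. Notices}, (7):303--309, 1994.

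\bibitem{SS95} H.~Smith and C.~Sogge. On the critical semilinear wave equation outside convex obstacles. {\em J. Amer. Math. Soc.}, 8:879--916, 1995.

\bibitem{SS00} H.~Smith and C.~Sogge. Global Strichartz estimates for nontrapping perturbations of the Laplacian. {\em Comm. Partial Differential Equations}, 25:2171--2183, 2000.

\bibitem{Struwe} M.~Struwe. Globally regular solutions to the $u^5$ Klein--Gordon equation. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 15:495--513, 1988.

\bibitem{Tao} T.~Tao. Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions. {\em Dyn. Partial Differ. Equ.}, 3:93--110, 2006.

\end{thebibliography}

\end{document}
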